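\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\FH{\text{\rm FH}}
\def\dist{\operatorname{dist}}
\def\interior{\operatorname{int}}
\def\length{\operatorname{length}}
\def\ve{\varepsilon}

\begin{document}
\title{Symplectic squeezing of disc cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact $n$-manifold with boundary, carrying a reversible Finsler metric of inradius $r$, and assume that $TM\otimes\C$ is trivial.
We embed the disc cotangent bundle of $M$ symplectically into every cylinder of area greater than $8nr$.
The proof rests on a sharp inequality: there are functions on $M$ with $|df|\ge1$ whose oscillation is arbitrarily close to $2nr$, or smaller.
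It follows that for any bounded open set in $\R^n$, convex or not, all normalized capacities of the disc cotangent bundle lie between $\pi r$ and $8nr$.
We also show that finitely many parallel Lagrangian planes form a barrier in a ball of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
We identify $T^*\R^n$ with $\C^n$ by $z=q+ip$, and use the symplectic form $\sum_j dp_j\wedge dq_j$. For $a>0$ put
\[
B^{2n}(a):=\{\pi|z|^2<a\},\qquad Z^{2n}(a):=\{\pi|z_1|^2<a\}.
\]
The \textit{cylindrical capacity} $c_Z(U)$ of a symplectic $2n$-manifold $U$ is the infimum of all $a$ such that $U$ embeds symplectically into $Z^{2n}(a)$. It is the largest normalized symplectic capacity.

For a smooth bounded domain $V\subset\R^n$, Irie \cite{Ir2} computed the symplectic homology of the disc cotangent bundle $D^*V$. He deduced that its Floer-Hofer capacity satisfies
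\begin{equation}\label{eq:Irie}
2r(V)\le c_\FH(D^*V)\le 2(n+1)r(V),
\end{equation}
where $r(V)$ is the inradius. The upper bound says that certain holomorphic obstructions to squeezing $D^*V$ vanish. It does not produce a squeezing. We construct one, and we do so for arbitrary metrics.

The following notation is used throughout.
\begin{itemize}
\item $M$ is a compact connected manifold of dimension $n\ge2$ with nonempty boundary.
\item $|\cdot|$ is a smooth, strongly convex, reversible Finsler metric on $M$, for instance a Riemannian one. The dual norm is also written $|\cdot|$.
\item $D^*M:=\{(q,p)\in T^*M \mid q\in\interior M,\ |p|<1\}$.
\item $r(M):=\max_{q\in M}\dist(q,\partial M)$.
\end{itemize}
If $D^*M$ embeds symplectically into $\C^n$, then the complex vector bundle $TM\otimes\C$ is trivial. We need no other hypothesis.

\begin{thm}\label{thm:main}
If $TM\otimes\C$ is trivial, then
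\[
c_Z(D^*M)\le 8n\,r(M).
\]
\end{thm}

Neither curvature, nor injectivity radius, nor the shape of the boundary enters this bound. The linear growth in $n$ is optimal, already for convex domains in normed spaces (Proposition \ref{prop:simplex}).

\subsection{Width and inradius}
Theorem \ref{thm:main} is the combination of a symplectic statement and a metric one. They are linked by the following quantity.

\begin{defn}
The \textit{width} of $M$ is
\[
w(M):=\inf\{\max f-\min f \mid f\in C^\infty(M),\ |df|\ge1 \text{ everywhere}\}.
\]
\end{defn}

\begin{thm}\label{thm:squeeze}
If $TM\otimes\C$ is trivial, then $c_Z(D^*M)\le 4\,w(M)$.
\end{thm}

\begin{thm}\label{thm:width}
For every $M$,
\[
2\,r(M)\le w(M)\le 2n\,r(M).
\]
The upper bound is an equality when $M$ is the complement of an open metric ball of radius less than $\pi/2$ in the round projective space $\R P^n$.
\end{thm}

\begin{rem}
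In the Riemannian case, an inequality $w(M)\le C_n\,r(M)$ with a dimensional constant $C_n$ is due to Irie \cite{Ir1}. He used it to bound the displacement energy of $D^*M$, which is at most $2w(M)$. Theorem \ref{thm:width} identifies the best constant. Theorem \ref{thm:squeeze} passes from displacing to squeezing.
\end{rem}

Here are the ideas. If $|df|\ge1$, there is a vector field $Y$ with $Yf=1$ and $|Y|\le1$. The functions $f(q)$ and $p(Y)$ are then canonically conjugate, and they map $D^*M$ into a rectangle of area $2(\max f-\min f)$. To obtain an embedding one needs $2n-2$ further coordinates. They should come from the orbit space of $Y$, which is usually not Hausdorff. We immerse this space into $\C^{n-1}$ as a Lagrangian, one level of $f$ at a time, and remove the double points by doubling the rectangle. The last step is a version of the folding used by Guth \cite{Gu}.

For Theorem \ref{thm:width} we take a vector field with very short orbits near the cut locus, and stretch a thin collar out to $\partial M$. An orbit then becomes long only where it was almost tangent to the collar, and a generic orbit has at most $n-1$ tangencies. Such tangency counts are studied systematically by Katz \cite{Ka}.

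\subsection{Billiard tables and Lagrangian barriers}
For a bounded open set $V\subset\R^n$ with $n\ge2$, let $D^*V:=V\times\{|p|<1\}$, and let $r(V)$ be the supremum of the radii of Euclidean balls in $V$. No regularity of $\partial V$ is assumed.

\begin{cor}\label{cor:table}
Every normalized symplectic capacity $c$ satisfies
\[
\pi\,r(V)\le c(D^*V)\le 8n\,r(V).
\]
\end{cor}

Thus, up to absolute constants, \eqref{eq:Irie} holds for all normalized capacities at once. For smooth domains we get $c_Z(D^*V)\le 4n\,c_\FH(D^*V)$. By \cite{OAI}, the constant $\pi$ can be replaced by $4$.

\begin{rem}
Earlier comparisons between $c_Z$ and smaller capacities rely on convexity. Viterbo \cite{Vi} compared all capacities of a convex body up to a factor $4n^2$. Gluskin and Ostrover \cite{GO} showed that on centrally symmetric convex bodies $c_Z$ is at most four times the Ekeland-Hofer-Zehnder capacity. On convex domains in $\R^4$ these two capacities are equal \cite{AEK}. For convex tables, the inradius bound on the shortest periodic billiard trajectory is due to Artstein-Avidan and Ostrover \cite{AO}.
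\end{rem}

The second application concerns a question studied by Sackel, Song, Varolgunes and Zhu \cite{SSVZ}: how much must be removed from a ball before the rest fits into a thin cylinder?

\begin{cor}\label{cor:barrier}
Let $n\ge2$ and $A>2a>0$.
\begin{enumerate}
\item There is a finite union $E$ of parallel Lagrangian planes such that $B^{2n}(A)\setminus E$ embeds symplectically into $Z^{2n}(a)$.
\item No closed set $E$ of Hausdorff dimension less than $n$ has this property.
\end{enumerate}
\end{cor}

\begin{rem}
Lagrangian barriers were discovered by Biran \cite{Bi}. In dimension four, Opshtein and Schlenk \cite{OS} found Lagrangian complexes whose complements squeeze into arbitrarily thin cylinders. We understand that Opshtein has extended their method to higher dimensions, so we claim no novelty for the mere existence of some $n$-dimensional barrier. The point of (1) is that disjoint parallel planes suffice. Part (2) is a short consequence of a theorem of Swoboda and Ziltener \cite{SZ}.
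\end{rem}

Three things are not proved here. We do not claim that the constant $8$ is optimal. We do not claim that our embeddings extend to symplectomorphisms of $\C^n$. Finally, we do not decide whether the normalized capacities of $D^*V$ agree up to a factor independent of $n$.

\subsection{Organization of the paper}
Section 2 collects standard facts on cut loci and Lagrangian immersions. Theorem \ref{thm:squeeze} is proved in Section 3, and Theorem \ref{thm:width} in Section 4. These two sections are independent of each other, and together they prove Theorem \ref{thm:main}. Section 5 contains the corollaries and the example showing that the order $n$ is optimal.

\section{Preliminaries}

We attach an open collar to $M$ and call the result $M^+$. The flow of a vector field is denoted by $\varphi_t$. An \textit{orbit segment} is the restriction of an integral curve to a compact interval.

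\subsection{Cut locus}\label{sec:cut}
For $\theta\in\partial M$, let $\gamma_\theta$ be the unit speed geodesic leaving $\partial M$ normally at $\theta$. Let $\ell(\theta)$ be the largest $t$ such that $\dist(\gamma_\theta(t),\partial M)=t$. The following facts are standard; see \cite{LN} for the Finsler case.
\begin{itemize}
\item The function $\ell$ is continuous, and $0<\ell\le r(M)$.
\item The map $(\theta,t)\mapsto\gamma_\theta(t)$ is a diffeomorphism from $\{0\le t<\ell(\theta)\}$ onto an open dense subset $M^\circ$ of $M$.
\end{itemize}
We use $(\theta,t)$ as coordinates on $M^\circ$. Since the metric is reversible, $|\pm\partial_t|=1$.

\subsection{Legendrian immersions}
Let $\Sigma$ be a manifold of dimension $m\ge1$. A \textit{Legendrian immersion} is a map $\Lambda=(\lambda,\zeta):\Sigma\to\C^m\times\R$ such that $\lambda$ is an immersion and $d\zeta=\lambda^*\sum_j p_jdq_j$. In particular $\lambda$ is Lagrangian.

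Let $E$ be a real vector bundle of rank $m$. A \textit{Lagrangian framing} of $E$ is a smooth map $\sigma:E\to\C^m$ which sends each fibre linearly and isomorphically onto a Lagrangian subspace. If $E\otimes\C$ is trivial, then $E$ has a Lagrangian framing: choose a metric on $E$ and restrict a unitary trivialization.

We use the relative $h$-principle of Gromov and Lees in the following form \cite[\S16.1]{EM}.

\begin{thm}\label{thm:GL}
Let $A\subset\Sigma$ be compact, and let $\Lambda$ be a Legendrian immersion defined near $A$. Let $\sigma$ be a Lagrangian framing of $T\Sigma$ equal to $d\lambda$ near $A$. Then there is a Legendrian immersion $\Lambda'$ of $\Sigma$, equal to $\Lambda$ near $A$, such that $d\lambda'$ is homotopic to $\sigma$ through Lagrangian framings which are fixed near $A$.
\end{thm}

We call $\lambda$ \textit{generic on} a compact set $C$ if $\lambda|_C$ has no triple points and all its double points are transverse. This property persists when $C$ is slightly enlarged and $\lambda$ is slightly perturbed in $C^1$.

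\begin{lem}\label{lem:generic}
Let $A\subset C$ be compact subsets of $\Sigma$, and let $\Lambda$ be a Legendrian immersion with $\lambda$ generic on $A$. After an arbitrarily small Legendrian perturbation with compact support disjoint from $A$, the map $\lambda$ is generic on $C$.
\end{lem}

\begin{proof}
Choose a compact neighborhood $A'$ of $A$ on which $\lambda$ is generic. Locally, in suitable linear symplectic coordinates, $\lambda$ is the graph of a differential $dh$. Adding compactly supported functions to $h$ gives Legendrian perturbations which move a given value $\lambda(x)$ in any direction. We use such perturbations at all points of $C\setminus\interior A'$, with supports disjoint from $A$.

Pairs and triples contained in $A'$ cause no trouble if the perturbation is small. In any other pair or triple with a common image, each point outside $A'$ can be moved independently, and two points inside $A'$ already meet transversally. By parametric transversality we can therefore make all double and triple points near $C$ transverse. Transverse triple points do not exist, since $3m<4m$.
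\end{proof}

\subsection{Tubular neighborhoods}
We need Weinstein's neighborhood theorem in a form involving no choices.

\begin{lem}\label{lem:Weinstein}
To every Lagrangian immersion $\lambda:\Sigma\to\C^m$ one can assign a germ, along the zero section, of a symplectic local diffeomorphism $W_\lambda:T^*\Sigma\to\C^m$ extending $\lambda$. The assignment commutes with restriction to open subsets and with diffeomorphisms of $\Sigma$.
\end{lem}

\begin{proof}
Let $\eta\mapsto\eta^\sharp$ be the duality given by the metric induced by $\lambda$, and put
\[
W_0(x,\eta):=\lambda(x)+i\,d\lambda(\eta^\sharp).
\]
The pullback of the standard form by $W_0$ equals the canonical form at all points of the zero section. Apply Moser's method to the linear path between these two forms, using the primitive given by fibrewise radial integration. The resulting vector field vanishes on the zero section. Its time-one map corrects $W_0$ to a symplectic germ, and each step is natural in $\lambda$.
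\end{proof}

\section{Proof of Theorem \ref{thm:squeeze}}

\subsection{Outline}
Put $m:=n-1$ and fix $b>w(M)$. Choose $f$ with $|df|\ge1$ and $0<f<b$ on $M$. Let $Y$ be the Legendre dual of $df$ divided by $|df|^2$, so that $Yf=1$ and $|Y|\le1$. After shrinking the collar, $f$ and $Y$ extend to $M^+$ with $Yf=1$. We write
\[
\Sigma_t:=f^{-1}(t)\subset M^+,\qquad E:=\ker df .
\]
The flow of $Y$ sends levels of $f$ to levels of $f$, and so it preserves $E$.

\begin{defn}
Let $K\subset M^+$ be compact. A smooth map $\Lambda=(\lambda,\zeta)$ from a neighborhood of $K$ to $\C^m\times\R$ is \textit{adapted to} $K$ if:
\begin{enumerate}
\item[(A1):] $Y\Lambda=0$.
\item[(A2):] The restriction of $\Lambda$ to each level $\Sigma_t$ is a Legendrian immersion.
\item[(A3):] This restriction of $\lambda$ is generic on $K\cap\Sigma_t$ for every $t$.
\end{enumerate}
A \textit{double point} is a pair $(x,x')$ with $x\ne x'$, $f(x)=f(x')$ and $\lambda(x)=\lambda(x')$.
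\end{defn}

By (A2), double points stay away from the diagonal, so those in $K\times K$ form a compact set. By compactness, a map adapted to $K$ is also adapted to some compact neighborhood of $K$.

The theorem follows from two lemmas, which are proved in Sections 3.2 and 3.3.

\begin{lem}\label{lem:adapted}
There is a map $\Lambda$ adapted to $M$.
\end{lem}

\begin{lem}\label{lem:chi}
Given such a $\Lambda$, there is a smooth function $\chi$ near $M$, with values in $[0,1]$ and $Y\chi=0$, such that $|\chi(x)-\chi(x')|=1$ for every double point $(x,x')\in M\times M$.
\end{lem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:squeeze}}]
Every point of $M$ lies in a flow box $N\times I$, where $f$ is the coordinate on the interval $I$ and $Y=\partial/\partial f$. Over this box the cotangent bundle splits as $T^*N\times T^*I$. The two components of a covector $p$ are $p|_E$ and $p(Y)$. By (A1) and (A2), $\lambda$ is given on the box by a Lagrangian immersion of $N$.

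By the naturality in Lemma \ref{lem:Weinstein}, the germs $W_\lambda$ of different boxes agree. They define a smooth map $W$ with values in $\C^m$, on a neighborhood of the zero section of $E^*$ over a neighborhood of $M$. In each box, $W$ is a symplectic local diffeomorphism $T^*N\to\C^m$ which does not depend on the coordinate in $I$.

Fix $\kappa>2$. For a covector $p$ at $q$, set $\tilde p:=p+\kappa\,d(f\chi)_q$. The map $(q,p)\mapsto(q,\tilde p)$ is symplectic, and
\[
\tilde p(Y)=p(Y)+\kappa\chi(q).
\]
For large $R$, define on a neighborhood of the compact set $\overline{D^*M}$
\[
\Phi_R(q,p):=\Bigl(f(q)+i\,\tilde p(Y),\ R\cdot W\bigl(q,R^{-2}\,\tilde p|_E\bigr)\Bigr)\in\C\times\C^m .
\]
The fibre scaling by $R^{-2}$ and the dilation by $R$ have cancelling effects on the symplectic form. Hence $\Phi_R$ is a symplectic local diffeomorphism.

We claim that $\Phi_R$ is injective on $\overline{D^*M}$ for large $R$. Otherwise there are $R_j\to\infty$ and distinct points $(q_j,p_j)$, $(q_j',p_j')$ with the same image under $\Phi_{R_j}$. We may assume that they converge to $(x,p)$ and $(x',p')$. Comparing the first components, and the second components divided by $R_j$, we obtain
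\[
f(x)=f(x'),\qquad \lambda(x)=\lambda(x'),\qquad p(Y)+\kappa\chi(x)=p'(Y)+\kappa\chi(x').
\]

If $x\ne x'$, then $(x,x')$ is a double point. Lemma \ref{lem:chi} gives $|p(Y)-p'(Y)|=\kappa>2$, which contradicts $|p|,|p'|,|Y|\le1$.

If $x=x'$, then for large $j$ both points lie over one flow box. The arguments of $W$ lie in a fixed neighborhood of $(x,0)$ in $T^*N$ on which $W$ is injective. So the two points $(q_j,\tilde p_j)$ and $(q'_j,\tilde p'_j)$ have the same $T^*N$-component. They also have the same $T^*I$-component, which is the first component of $\Phi_{R_j}$. Hence they coincide, a contradiction.

The first component of $\Phi_R$ maps $D^*M$ into the rectangle $(0,b)\times(-1,1+\kappa)$. This rectangle is symplectomorphic to a disc of area $(2+\kappa)b$. Now let $\kappa\to2$ and $b\to w(M)$.
\end{proof}

\subsection{Construction of an adapted map}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:adapted}}]
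The bundle $(E\otimes\C)\oplus\C\cong TM^+\otimes\C$ is trivial. The sphere $U(n)/U(n-1)=S^{2n-1}$ is $(2n-2)$-connected and $M^+$ has dimension $n\le 2n-2$. So any two unit sections of the trivial bundle $\C^n$ are homotopic, and $E\otimes\C$ is trivial. Thus $E$ has a Lagrangian framing $\sigma$.

Choose $0=t_0<t_1<\dots<t_k=b$ so finely that the flow of $Y$, started anywhere in $M$, is defined for times of absolute value at most $\max_i(t_{i+1}-t_i)$. Put $K_i:=M\cap\{f\le t_i\}$. We prove the following by induction on $i$:
\begin{quote}
There are a map $\Lambda$ adapted to $K_i$, and a Lagrangian framing $\sigma$ of $E$ over $M^+$, such that $\sigma=d\lambda|_E$ near $K_i$.
\end{quote}
The set $K_0$ is empty, and $K_k=M$.

Assume the statement for $i$, and put
\[
\Sigma:=\Sigma_{t_i},\qquad A:=M\cap\Sigma,\qquad S:=M\cap f^{-1}([t_i,t_{i+1}]).
\]
Then $K_{i+1}=K_i\cup S$ and $K_i\cap S=A$. The projection $\varpi(x):=\varphi_{t_i-f(x)}(x)\in\Sigma$ is defined near $S$. On each level of $f$ it is an injective local diffeomorphism.

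Apply Theorem \ref{thm:GL} to $\Lambda|_\Sigma$ and $\sigma|_\Sigma$, and then Lemma \ref{lem:generic} with $C=\varpi(S)$. We get a Legendrian immersion $\Lambda'$ of $\Sigma$ such that:
\begin{itemize}
\item $\Lambda'=\Lambda$ near $A$, and $\lambda'$ is generic on $\varpi(S)$;
\item $d\lambda'$ is homotopic to $\sigma|_\Sigma$, by a homotopy fixed near $A$.
\end{itemize}
By (A1), the maps $\Lambda$ and $\Lambda'\circ\varpi$ agree on a neighborhood of $A$ in $M^+$. We glue $\Lambda$ near $K_i$ to $\Lambda'\circ\varpi$ near $S$. The resulting map is adapted to $K_{i+1}$.

It remains to update $\sigma$. Near $S$, pull $\sigma$ back by the flow for time $s(t_i-f(x))$, where $0\le s\le1$. This is a homotopy from $\sigma$ to $\sigma|_\Sigma\circ d\varpi$. It is constant near $A$, because there $\sigma=d\lambda|_E$ is invariant under the flow. Follow it by the pullback of the homotopy from $\sigma|_\Sigma$ to $d\lambda'$.

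Extended as the constant homotopy near $K_i$, this deforms $\sigma$ near $K_{i+1}$ into the differential of the glued map. Cutting off the homotopy parameter gives the required framing over $M^+$.
\end{proof}

\subsection{Separation of double points}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:chi}}]
Let $K$ be a compact neighborhood of $M$ to which $\Lambda$ is adapted. Since $Yf=1$, no orbit is closed, and each orbit leaves $M$ in both time directions. So every point of $M$ lies on an orbit segment in $\interior K$ whose two endpoints are outside $M$. We call such segments \textit{good}.

Let $(x,x')\in M\times M$ be a double point, and choose good segments $I\ni x$ and $I'\ni x'$. By (A3), this double point is isolated within its level. By (A1), all double points close to it then lie in $I\times I'$.

The double points in $M\times M$ form a compact set. Hence finitely many good segments $I_1,\dots,I_l$ contain both members of every such double point. Merging segments which meet, we may assume that they are pairwise disjoint. On each of them $\lambda$ is constant and $f$ is injective.

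Call $I_j$ and $I_{j'}$ adjacent if $\lambda(I_j)=\lambda(I_{j'})$ and the intervals $f(I_j)$, $f(I_{j'})$ meet. The two members of a double point lie on distinct adjacent segments.

Order the segments by the left endpoints of the intervals $f(I_j)$. If $I_j$ were adjacent to two earlier segments, all three intervals would contain the left endpoint of $f(I_j)$. This would give a triple point in $K$, contrary to (A3). So each segment has at most one earlier neighbor. We can therefore colour the segments $0$ and $1$ so that adjacent segments have different colours.

Thicken the segments to pairwise disjoint flow boxes $D_j\times I_j$, where $D_j$ is a small transverse disc and the two ends of each box are disjoint from $M$. On a box of colour $1$, let $\chi$ be a function of the $D_j$-coordinate, with values in $[0,1]$, equal to $1$ at the centre and to $0$ near $\partial D_j$. Elsewhere put $\chi:=0$. This function is smooth and flow invariant away from the ends of the boxes, hence near $M$. On each $I_j$ it equals the colour of $I_j$.
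\end{proof}

\section{Width and inradius}

In this section we prove Theorem \ref{thm:width}. We abbreviate $r:=r(M)$.

\subsection{Outline}
The lower bound is easy. Let $|df|\ge1$, and choose $Y$ with $Yf=1$ and $|Y|\le1$. Start at a point at distance $r$ from $\partial M$. In either time direction, the orbit needs time at least $r$ to reach $\partial M$. So $f$ varies by at least $2r$.

For the upper bound we work with vector fields instead of functions.

\begin{lem}\label{lem:function}
Let $Y$ be a smooth unit vector field on $M$ which has no orbit segment of length $L$ in $M$. Then $w(M)\le L$.
\end{lem}

\begin{proof}
Extend $Y$ to a compactly supported vector field on $M^+$. Let $\psi\ge0$ be a smooth function on $M^+$ whose zero set is $M$, and put
\[
J(x,t):=\int_0^t\psi(\varphi_{-s}(x))\,ds .
\]
By hypothesis $J(x,L)>0$ for every $x\in M$. Hence $J(x,L)\ge\eta$ on $M$ for some $\eta>0$. Choose a smooth $\rho:\R\to[0,1]$ with $\rho(0)=1$ and $\rho=0$ on $[\eta,\infty)$, and define
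\[
f(x):=\int_0^L\rho(J(x,t))\,dt\in[0,L].
\]
At points of $M$ we have $YJ=\psi(x)-\psi(\varphi_{-t}(x))=-\partial_tJ$. Therefore
\[
Yf=\rho(0)-\rho(J(x,L))=1,
\]
and $|df|\ge1$ on $M$.
\end{proof}

The upper bound thus reduces to the next proposition, which is proved in Sections 4.2--4.4.

\begin{prop}\label{prop:field}
For every $\delta>0$ there is a smooth nowhere vanishing vector field on $M$ all of whose orbit segments have length at most $2nr+2\delta$.
\end{prop}

\subsection{A vector field with short orbits}
We use the coordinates $(\theta,t)$ of Section \ref{sec:cut}.

\begin{lem}\label{lem:short}
There are a smooth function $\tau_1$ on $\partial M$ with $0<\tau_1<\ell$, and a smooth unit vector field $X$ near the compact set
\[
P_1:=M\setminus\{t<\tau_1(\theta)\},
\]
such that $X$ has no orbit segment of length $\delta$ in $P_1$.
\end{lem}

\begin{proof}
Take a smooth triangulation of $M$ and subdivide it barycentrically many times. Label each vertex of the last subdivision by the dimension of the simplex of which it is the barycentre. Each $n$-simplex then has barycentric coordinates $u_0,\dots,u_n$ indexed by the labels. Consider the classical vector field
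\[
\dot u_k=u_k(k-\mu),\qquad \mu:=\sum_j j\,u_j .
\]
It is tangent to all faces, and the definitions on different simplices agree on common faces. So it is a Lipschitz vector field on $M$, each of whose orbits stays in one simplex.

Along an orbit,
\[
\dot\mu=\sum_k u_k(k-\mu)^2,
\]
which is positive except at the vertices. So the vertices are the only zeros. Moreover $k-\mu$ changes sign at most once, and so each $u_k$ has total variation at most $2$. If the subdivision is fine enough, all orbits have length less than $\delta/2$.

Since $M^\circ$ is dense, we can move the triangulation by a diffeomorphism close to the identity so that all vertices lie in $M^\circ$. All orbits still have length less than $\delta$. Since $\ell$ is continuous, we can choose a smooth $\tau_1$ with $0<\tau_1<\ell$ such that all vertices lie in $\{t<\tau_1(\theta)\}$.

Normalize the field to unit length near $P_1$, and let $X$ be a smooth unit field sufficiently $C^0$-close to it. If arbitrarily good approximations had orbit segments of length $\delta$ in $P_1$, then by the Arzel\`a-Ascoli theorem so would the original field. This proves the lemma.
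\end{proof}

In particular, $X$ has no closed orbit in $P_1$.

\subsection{Counting tangencies}
Choose a smooth $\tau_2$ with $\tau_1<\tau_2<\ell$, and put
\[
O:=\{\tau_1(\theta)<t<\tau_2(\theta)\}\subset\interior P_1,\qquad g_0:=\frac{\tau_1+\tau_2}{2}-t .
\]
Let $g$ be a smooth function on $O$ close to $g_0$ in the Whitney $C^\infty$ topology. Then $\partial_tg<0$, and $\{g=0\}$ is a graph over $\partial M$.

At a zero $x$ of $g$, let $k(x)\in\{0,1,\dots,\infty\}$ be the largest $k$ such that $X^jg(x)=0$ for all $j\le k$. Thus $k(x)=0$ means that the orbit crosses $\{g=0\}$ transversally at $x$.

\begin{lem}\label{lem:tangency}
One can choose $g$ so that every orbit segment $c$ of $X$ in $\interior P_1$ satisfies
\[
\sum_{x\in c\cap\{g=0\}}k(x)\le n-1 .
\]
\end{lem}

\begin{proof}
If the inequality fails, there are distinct points $x_1,\dots,x_s\in O$ on one orbit segment, and integers $k_i\ge1$ with $\sum_ik_i=n$, such that
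\begin{equation}\label{eq:contact}
X^jg(x_i)=0\qquad(0\le j\le k_i,\ 1\le i\le s).
\end{equation}
Only finitely many choices of $s$ and $(k_i)$ occur.

The $s$-tuples of distinct points on one orbit segment are parametrized by $x_1$ and $s-1$ flow times. They form an immersed submanifold of $O^s$ of dimension $n+s-1$. Since $X\ne0$, the equations \eqref{eq:contact} are $\sum_i(k_i+1)=n+s$ independent linear conditions on the jets of $g$ at these points.

So the bad multijets form a countable union of submanifolds of codimension
\[
sn-(n+s-1)+(n+s)=sn+1>\dim O^s .
\]
By the multijet transversality theorem \cite[Ch.~II, Theorem 4.13]{GG}, the multijet of a generic $g$ avoids them.
\end{proof}

\subsection{Stretching the collar}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:field}}]
Let $P\subset\interior P_1$ be the compact domain obtained from $M$ by removing the collar which lies between $\partial M$ and $\{g=0\}$. Then $\partial P=\{g=0\}$, and $g\le0$ on $P\cap O$. For small $\ve>0$ put
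\[
P^\ve:=P\cup\{0\le g\le\ve\}.
\]
Near $\partial P$ we may use $(\theta,g)$ as coordinates, and regard $t$ as a function $t(\theta,g)$.

Fix a smooth nondecreasing $\beta:(-\infty,1]\to[0,1]$ which vanishes on $(-\infty,1/2]$ and satisfies $\beta(1)=1$ and $\beta'(1)>0$. Define $\Psi_\ve:P^\ve\to M$ to be the identity on $P$. On $\{0\le g\le\ve\}$, let it send the point $(\theta,g)$ to $\gamma_\theta(T)$, where
\[
T:=t(\theta,g)\,\bigl(1-\beta(g/\ve)\bigr).
\]
We have $\partial_gT<0$, and $T=0$ for $g=\ve$. Hence $\Psi_\ve$ is a diffeomorphism onto $M$.

Recall that $t\le r$ and $|\pm\partial_t|=1$. It follows that every curve $c$ in $P^\ve$ close to $\partial P$ satisfies
\begin{equation}\label{eq:length}
\length(\Psi_\ve\circ c)\le C\cdot\length(c)+r\cdot\operatorname{Var}\bigl(\beta(g\circ c/\ve)\bigr).
\end{equation}
Here $\operatorname{Var}$ is the total variation, and $C\ge1$ does not depend on $\ve$.

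We claim that $(\Psi_\ve)_*X$ has the required property for small $\ve$. Suppose not. Then there are $\ve_j\to0$ and orbit segments $c_j$ of $X$ in $P^{\ve_j}$ with
\[
\length(\Psi_{\ve_j}\circ c_j)>2nr+2\delta .
\]
By Lemma \ref{lem:short}, $c_j$ has length less than $\delta$. After passing to a subsequence, $c_j$ converges smoothly to an orbit segment $c:[0,L]\to P$, where $0\le L\le\delta$.

By Lemma \ref{lem:tangency}, $c$ meets $\partial P$ at finitely many times $v_1,\dots,v_s$. The numbers $k_i:=k(c(v_i))$ satisfy $\sum_ik_i\le n-1$. Since $c$ stays in $P$, the case $k_i=0$ can occur only at the two endpoints. In all other cases $k_i+1\le2k_i$. Therefore
\begin{equation}\label{eq:count}
\sum_{i=1}^s(k_i+1)\le2(n-1)+2=2n .
\end{equation}

Choose disjoint open intervals $U_i\ni v_i$ of total length less than $\delta/C$. Take them so small that the derivative of order $k_i+1$ of $g\circ c$ has no zero on $\overline{U_i}$; here $c$ is prolonged slightly if $v_i$ is an endpoint. For large $j$, the same holds for $g\circ c_j$.

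By Rolle's theorem, $(g\circ c_j)'$ has at most $k_i$ zeros in $U_i$. So $g\circ c_j$ has at most $k_i+1$ intervals of monotonicity there. On each of them, $\beta(g\circ c_j/\ve_j)$ has variation at most $1$.

Outside the intervals $U_i$, the segment $c_j$ lies in $P$ for large $j$, and there $\Psi_{\ve_j}$ is the identity. Now \eqref{eq:length} and \eqref{eq:count} give
\[
\length(\Psi_{\ve_j}\circ c_j)\le\delta+C\cdot\frac{\delta}{C}+2nr .
\]
This contradiction proves the claim.
\end{proof}

\subsection{The equality case}
Let $\R P^n$ be the quotient of the unit sphere. Let $B_\rho$ denote the open ball of radius $\rho$ about a fixed point; it is contractible for $\rho<\pi/2$. Put $M:=\R P^n\setminus B_\rho$, so that $r(M)=\pi/2-\rho$.

Suppose that $w(M)<2n\,r(M)$. Then there are $b<2r(M)$ and a function $f$ with $|df|\ge1$ and $\max f-\min f<nb$. Choose $Y$ on $M$ with $Yf=1$ and $|Y|\le1$, and extend it to $\R P^n$ keeping $|Y|\le1$.

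No orbit stays in $M$ for time $nb$. Hence the open sets
\[
\varphi_{jb}(U)\quad(j=0,\dots,n-1),\qquad\text{where}\quad U:=\bigcup_{|t|\le b/2}\varphi_t(B_\rho),
\]
cover $\R P^n$.

The set $U$ lies in the contractible ball $B_{\rho+b/2}$, and each $\varphi_{jb}$ is isotopic to the identity. So the generator $\alpha\in H^1(\R P^n;\Z_2)$ vanishes on each of these $n$ sets. The usual Lusternik-Schnirelmann argument gives $\alpha^n=0$, which is false. This completes the proof of Theorem \ref{thm:width}. \qed

\section{Domains in Euclidean space}

\subsection{Billiard tables}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:table}}]
If $V$ contains a ball of radius $\rho$, then $D^*V$ contains a translate of the ellipsoid $\{|q|^2/\rho^2+|p|^2<1\}$. This ellipsoid is symplectomorphic to $B^{2n}(\pi\rho)$, which gives the lower bound.

For the upper bound, let $\ve>0$, and let $B$ be a closed ball containing $\bar V$ in its interior. Choose a finite set $Q\subset(\interior B)\setminus V$ such that every point of $B$ is within distance $r(V)+\ve$ of $Q\cup\partial B$. Remove from $B$ the open balls of a small radius $\delta$ about the points of $Q$. The result $M$ satisfies $r(M)\le r(V)+\ve$, and $TM$ is trivial.

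Fix disjoint balls in $\interior B$ about the points of $Q$, of a radius $\rho_0$ independent of $\delta$. In each of them apply the radial map $\rho\mapsto\rho+\delta h(\rho)$. Here $h$ is a fixed nonincreasing function, equal to $1$ near $0$ and to $0$ near $\rho_0$. For small $\delta$ this defines a diffeomorphism
\[
F:(\interior B)\setminus Q\to\interior M\qquad\text{with}\qquad\|dF^{-1}\|\le1+\ve .
\]
Its cotangent lift embeds $D^*V$ into $\{(q,p)\mid q\in\interior M,\ |p|<1+\ve\}$. This is the disc cotangent bundle of $M$ for the metric multiplied by $1+\ve$. Theorem \ref{thm:main} gives
\[
c_Z(D^*V)\le8n(1+\ve)(r(V)+\ve).
\]
Finally let $\ve\to0$.
\end{proof}

\subsection{Optimality of the order}

\begin{prop}\label{prop:simplex}
In Theorem \ref{thm:main}, the factor $8n$ cannot be replaced by any number smaller than $n+1$. This remains true for convex domains in normed spaces.
\end{prop}

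\begin{proof}
Let $K:=\{x\in\R^{n+1}\mid x_i\ge0,\ \sum_ix_i=1\}$. On its tangent space use the norm $\frac12\sum_i|v_i|$, and let $T$ be the dual unit ball. The distance from $x\in K$ to $\partial K$ is $\min_ix_i$, so the inradius is $1/(n+1)$.

By \cite[Theorem 2.13]{AO} and \cite[Theorem 2.1]{ABKP}, the Hofer-Zehnder capacity of $K\times T$ is the least length of a closed polygon which cannot be translated into $\interior K$. Such a polygon $x(t)$ satisfies $\sum_i\min_tx_i(t)\le0$. Its length is at least
\[
\frac12\sum_i2\bigl(x_i(0)-\min_tx_i(t)\bigr)\ge1 .
\]
Hence $c_Z(K\times T)\ge1$, which is $n+1$ times the inradius. To conclude, approximate $K$ and $T$ from outside by smooth strongly convex bodies, keeping $T$ symmetric.
\end{proof}

\subsection{Lagrangian barriers}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:barrier}}]
(1) Let $\rho:=\sqrt{A/\pi}$ and $V:=\{|q|<\rho\}\setminus\ve\Z^n$, so that $r(V)\le\ve\sqrt n/2$. Let $E$ be the union of the planes $\{q\}\times\R^n$ with $q\in\ve\Z^n$ and $|q|<\rho$. Then $B^{2n}(A)\setminus E$ lies in $V\times\{|p|<\rho\}$, which is symplectomorphic to $D^*(\rho V)$. By Corollary \ref{cor:table},
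\[
c_Z\bigl(B^{2n}(A)\setminus E\bigr)\le4n^{3/2}\rho\,\ve .
\]
This is less than $a$ for small $\ve$.

(2) Swoboda and Ziltener \cite{SZ} constructed a compact set $S$ in the closure of $B^{2n}(2a)$, no neighborhood of which embeds symplectically into $Z^{2n}(a)$. It is the union of a closed Lagrangian submanifold and the image of a smooth map from $S^2$. So its upper box dimension is $n$.

If $E$ has Hausdorff dimension less than $n$, then $E\times S$ has Hausdorff dimension less than $2n$. Hence the set of differences $E-S$ has measure zero. Take a short vector $v\notin E-S$. Then $S+v$ lies in the open set $B^{2n}(A)\setminus E$, which therefore does not embed into $Z^{2n}(a)$.
\end{proof}

\end{document}
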